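# Commonness of linear systems is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saad and Wolf asked which systems of linear equations are common, meaning that a random two-colouring minimises the number of monochromatic solutions. Single equations were classified by Fox, Pham and Zhao over finite fields, and by Versteegen in abelian groups. We prove that no algorithmic classification exists for systems. Commonness is undecidable over every fixed finite field of odd order, and also in large cyclic groups of prime order, even for coefficients in $\{0,\pm1\}$. Over these fields, the Sidorenko inequality above any fixed small density is undecidable too. Over $\mathbb F_2$ we disprove the conjectured classification of Sidorenko systems due to Frederickson and Yepremyan.

## 1. Introduction

A *system* is an integer $R\times K$ matrix $L$ whose columns generate $\mathbb Z^R$. For a finite abelian group $G$ and $f:G\to\mathbb R$, put
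$$t_L(f)=\mathbb E_{y\in G^K:\,Ly=0}\ \prod_{i=1}^K f(y_i),$$
and write $t_L(A)=t_L(1_A)$. The system is *common in $G$* if
$$t_L(A)+t_L(G\setminus A)\ge 2^{1-K}\qquad\text{for all }A\subseteq G.$$
It is *common over $\mathbb F_q$* if it is common in every $\mathbb F_q^n$. It is *common in large prime cyclic groups* if the inequality holds in $\mathbb Z_p$ up to $o(1)$ as $p\to\infty$. It is *Sidorenko over $\mathbb F_q$* if $t_L(f)\ge(\mathbb Ef)^K$ for all $n$ and all $f:\mathbb F_q^n\to[0,1]$. Sidorenko systems are common, by convexity.

### Previous work

Saad and Wolf [SW] posed the problem of classifying common and Sidorenko systems.

A single equation with nonzero coefficients over $\mathbb F_q$ is Sidorenko exactly when its coefficients cancel in pairs. It is common exactly when they cancel in pairs or their number is odd [CCS, SW, FPZ]. Versteegen [V1] extended this to all large abelian groups of order coprime to the coefficients.

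For several equations the results are partial. Systems containing a four-term progression are uncommon [KLM1, V2]. Necessary conditions and sufficient conditions for the Sidorenko property appear in [KLM2, Alt]. Generic pairs of equations in an even number of variables are uncommon over large prime fields [AL, DLZ]. Dong, Li and Zhao [DLZ] classified two equations in five variables over large prime fields, apart from two cases.

A full classification has been conjectured only for Sidorenko systems over $\mathbb F_2$. Frederickson and Yepremyan [FY1] conjectured that every affine configuration over $\mathbb F_2$ is Sidorenko, and restated this in October 2026 [FY2].

Hatami and Norine [HN] proved that linear inequalities between graph densities are undecidable; see also [BRW]. Li [Li] proved an additive analogue. In these results the input is an arbitrary signed combination of densities. They do not apply to commonness, which is one prescribed inequality for one system.

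### Results

**Theorem A.** There is an algorithm which, given a multivariate integer polynomial $\Pi$, outputs a system $L$ with coefficients in $\{0,\pm1\}$ and the following properties.

1. If $\Pi$ has no zero in the nonnegative integers, then $L$ is common in every abelian group $G$ of odd order. Moreover, $t_L(f)\ge(\mathbb Ef)^K$ for all $f:G\to[0,1]$ with $\mathbb Ef\ge2/5$.
2. If $\Pi$ has such a zero, then there is $\eta>0$ such that every sufficiently large abelian group $G$ of odd order has a subset $A$ with $t_L(A)+t_L(G\setminus A)\le2^{1-K}-\eta$.

**Corollary.** Fix an odd prime power $q$.

1. No algorithm decides whether a system is common over $\mathbb F_q$. No algorithm decides whether a system is common in large prime cyclic groups.
2. The least $n$ for which an uncommon system fails to be common in $\mathbb F_q^n$ is not bounded by any computable function of $K$.
3. If ZFC is consistent, then some system is common over $\mathbb F_q$ but cannot be proved so in ZFC.

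*Proof.* Part 1 follows from Theorem A and the undecidability of Hilbert's tenth problem [Mat]. A bound as in part 2 would reduce commonness to a finite check. If part 3 failed, we could decide commonness by searching simultaneously for a proof and for a bad colouring. ∎

In a fixed characteristic we can make the systems *translation-invariant*, meaning that all row sums vanish, and lower the density threshold at will.

**Theorem B.** Fix an odd prime $p$ and a rational $\alpha_0\in(0,2/5]$. There is an algorithm which, given $\Pi$, outputs a system $L$ that is translation-invariant over $\mathbb F_p$ and has the following properties.

1. If $\Pi$ has no zero in the nonnegative integers, then $L$ is common over $\mathbb F_p$, and $t_L(f)\ge(\mathbb Ef)^K$ for all $n$ and all $f:\mathbb F_p^n\to[0,1]$ with $\mathbb Ef\ge\alpha_0$.
2. Otherwise $L$ is uncommon over $\mathbb F_p$, and this inequality fails for some $f$ of mean $1/2$.

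For $B\subseteq\mathbb F_2^m$ and $f:\mathbb F_2^n\to\mathbb R$, let $t_B(f)=\mathbb E_\varphi\prod_{v\in B}f(\varphi(v))$, where $\varphi:\mathbb F_2^m\to\mathbb F_2^n$ is a uniformly random affine map. This is the solution density of the translation-invariant system formed by the affine relations of $B$.

**Theorem C.** There is an affine configuration $B\subseteq\mathbb F_2^m$ that is not common over $\mathbb F_2$. In particular, the Frederickson–Yepremyan conjecture is false.

We do not settle the decidability of commonness in characteristic 2, or of the Sidorenko property with no lower bound on the density.

### Method

We first encode $\Pi$ as a signed polynomial inequality $\Phi\ge0$ in the imaginary parts of the Fourier coefficients (§§3–5). Negating variables of a system produces both signs of each term of $\Phi$. A suitable disjoint union of systems therefore has $\log t_L$ equal, to first order, to a positive multiple of $\Phi$ plus a nonnegative penalty (§6).

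The main difficulty is the second-order term of the logarithm. It has the wrong sign, and its degree is lower than that of $\Phi$. We overcome this by building $\Phi$ from $m$-dimensional cubes. The gap in degree is then independent of $m$, while a spectrum of size $O(2^N)$ can contain about $m^N$ useful cubes.

The use of Hilbert's tenth problem follows [HN]. As in [FPZ, V1, DLZ], we construct colourings by prescribing their Fourier coefficients.

## 2. Preliminaries

Let $\Gamma$ be the dual group of $G$, written additively. If $L$ has columns $v_1,\dots,v_K$ and $w:\Gamma\to\mathbb C$, define
$$T_L(w)=\sum_{r\in\Gamma^R}\prod_{i=1}^K w(v_i\cdot r).$$
Normalise the Fourier transform by $\hat f(0)=\mathbb Ef$. Orthogonality of characters gives $t_L(f)=T_L(\hat f)$. Both $t_L$ and $T_L$ are multiplicative under *direct sums*, that is, unions of systems on disjoint sets of variables.

**Rounding.** Suppose any two coordinates of a random solution are independent and uniform. This holds if every $r\ne0$ has $v_i\cdot r\neq0$ for at least three indices $i$. Given $f:G\to[0,1]$, put each $y$ into $A$ independently with probability $f(y)$. A random solution has a repeated coordinate with probability at most $\binom K2/|G|$. Hence some $A$ satisfies
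$$t_L(A)+t_L(G\setminus A)\le t_L(f)+t_L(1-f)+K^2/|G|.\tag{1}$$

**Normal form.** Introduce a variable $a_0$ for the constant 1, variables for intermediate products, and fresh copies of variables as needed. This converts $\Pi=0$ into a problem $\mathcal D$ in nonnegative integers $a_0,\dots,a_n$, consisting of:

- the condition $a_0=1$;
- equations $\sum_i\lambda_ia_i=0$, for $\lambda$ in a finite set $\mathcal L\subset\mathbb Z^{n+1}$;
- equations $a_ia_j=a_l$, for $(i,j,l)$ in a finite set $\mathcal M$.

We arrange that all indices occurring in the triples of $\mathcal M$ are distinct and nonzero. The problem $\mathcal D$ is solvable if and only if $\Pi$ has a zero in the nonnegative integers.

## 3. A quartic form that detects solutions

Convolutions and norms on $\Gamma$ use counting measure. Given $\phi_0,\dots,\phi_n,\beta:\Gamma\to[0,\infty)$, put
$$\theta=\beta+\sum_i\phi_i,\qquad X_i=\sum_s\phi_i(s)^2.$$
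Let $\Lambda\ge1$ be an integer with $\sum_i|\lambda_i|\le\Lambda$ for all $\lambda\in\mathcal L$. Define $\Psi=\Psi_0+1000\Lambda^2\Psi_1$, where
$$\Psi_0=X_0^2-\tfrac32\sum_s\phi_0(s)^4,$$
$$\Psi_1=\|\beta*\theta\|_2^2+\sum_{\lambda\in\mathcal L}\Big(\sum_i\lambda_iX_i\Big)^2+\sum_{(i,j,l)\in\mathcal M}\|\phi_i*\phi_j-\phi_l*\phi_0\|_2^2 .$$

**Lemma 1.** Suppose $\mathcal D$ is unsolvable and $\operatorname{dist}(\phi_i(s),\{0,1\})\le\beta(s)$ for all $i$ and $s$. Then $\Psi\ge0$.

*Proof.* Choose sets $A_i$ with $|\phi_i-1_{A_i}|\le\beta$. Put $a_i=|A_i|$ and $\varepsilon=2\|\beta*\theta\|_2$, so that $\Psi_1\ge\varepsilon^2/4$. Both $\phi_i$ and $1_{A_i}$ are at most $\theta$, so
$$|\phi_i(s)\phi_j(t)-1_{A_i}(s)1_{A_j}(t)|\le\beta(s)\theta(t)+\theta(s)\beta(t).$$
It follows that
$$\|\phi_i*\phi_j-1_{A_i}*1_{A_j}\|_\infty\le\varepsilon.\tag{2}$$

In the expansion $\|\beta*\theta\|_2^2=\sum_{s+t=s'+t'}\beta(s)\theta(t)\beta(s')\theta(t')$, the terms with $(s',t')=(t,s)$ sum to $(\sum_s\beta(s)\theta(s))^2$. Hence $\sum_s|\phi_i(s)^2-1_{A_i}(s)|\le\varepsilon$. In particular $|X_i-a_i|\le\varepsilon$ and $\phi_0^2\le1+\varepsilon$. Therefore
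$$\Psi_0\ge X_0\big(X_0-\tfrac32(1+\varepsilon)\big)\ge-(1+\varepsilon)^2.\tag{3}$$

If $\varepsilon\ge1/(10\Lambda)$, then $(1+\varepsilon)^2\le121\Lambda^2\varepsilon^2\le1000\Lambda^2\Psi_1$, and we are done. Suppose now that $\varepsilon<1/(10\Lambda)$.

If $a_0\ge2$, then $X_0\ge1.9$, and the first inequality in (3) gives $\Psi_0\ge0$. If $a_0=0$, then $\Psi_0\ge-X_0^2/2\ge-\varepsilon^2/2$, so $\Psi\ge0$.

If $a_0=1$, then some equation of $\mathcal D$ fails. A failing linear equation gives $|\sum_i\lambda_iX_i|\ge0.9$. If $a_ia_j\ne a_l$, then the integer-valued functions $1_{A_i}*1_{A_j}$ and $1_{A_l}*1_{A_0}$ have different sums. They differ by at least 1 at some point, so (2) gives $\|\phi_i*\phi_j-\phi_l*\phi_0\|_2\ge0.8$. In both cases $\Psi_1\ge0.64$, while $\Psi_0\ge-1.21$. ∎

Expanding the squares shows that $\Psi$ is a rational linear combination of sums of the three shapes
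$$\begin{gathered}\sum_s\psi_1(s)\psi_2(s)\psi_3(s)\psi_4(s),\qquad\sum_{s,t}\psi_1(s)\psi_2(s)\psi_3(s+t)\psi_4(s+t),\\ \sum_{s,t,t'}\psi_1(s)\psi_2(s+t)\psi_3(s+t')\psi_4(s+t+t'),\end{gathered}\tag{4}$$
where $\psi_1,\dots,\psi_4\in\{\phi_0,\dots,\phi_n,\beta\}$.

## 4. Passing to a single function

### Parameters

Fix an odd integer $\nu\ge1$ and an integer $V\ge3$. Theorem A uses $(\nu,V)=(1,3)$, and Theorem B uses $(\nu,V)=(p,\lceil1/\alpha_0\rceil)$.

Let $c_0,\dots,c_n$ be distinct primes. Let $\mathcal R$ be the set of ratios of two elements of $\{\pm1,\pm c_0,\dots,\pm c_n\}$. Put
$$D=8|\mathcal R|+12,\qquad m=2^{\nu(D+10)},\qquad C_*=2^{2^{m+2}}V^{m+3}.$$
Choose an even integer $b\ge2$ so large that $g=2^{m+1}b$ satisfies
$$C_*(3/4)^{(g-4)/2}\le1/2.\tag{5}$$
Finally put $k=2g+D$, which is divisible by 4.

### Test polynomials

Let $Z=(Z_S)_{S\subseteq[m]}$ be real variables, and put $W(Z)=\prod_SZ_S^b$. Write $\mathbf 1$ for an all-ones vector.

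**Lemma 2.** One can compute nonnegative polynomials $P_0,\dots,P_n,Q\in\mathbb Q[Z]$, of degree at most $2|\mathcal R|+2$, such that:

- (a) $\operatorname{dist}(WP_i,\{0,1\})\le WQ$ everywhere;
- (b) at $Z=c_j\mathbf 1$ we have $WP_i=1_{i=j}$ and $Q=0$;
- (c) all $P_i$ and $Q$ vanish when $Z_\emptyset\in\mathcal R\setminus\{c_0,\dots,c_n\}$.

*Proof.* Let $q_i$ be the polynomial of degree less than $|\mathcal R|$ that equals 1 at $c_i$ and 0 on the rest of $\mathcal R$. Put
$$P_i=c_i^{-b2^m}q_i(Z_\emptyset)^2\,\ell_i(Z)^2.$$
Here $\ell_i$ is the rational affine function with $\ell_i(c_i\mathbf 1)=1$ whose gradient makes $\nabla(WP_i)$ vanish at $c_i\mathbf 1$.

Write $\rho_i=\|Z-c_i\mathbf 1\|_2^2$. The expansion of $WP_i-1$ about $c_i\mathbf 1$ has only terms of degree at least two. By summing the absolute values of its coefficients, we can compute an integer $C\ge1$ such that, for every $i$,
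$$|WP_i-1|\le C\rho_i/2\quad\text{whenever }\rho_i\le1.$$
Put $Q=C\sum_iP_i\rho_i$. The degree bounds, (b) and (c) are immediate.

For (a), if $C\rho_i\ge1$, then $0\le WP_i\le WQ$. If $C\rho_i<1$, then $WP_i\ge1/2$, so $WQ\ge C\rho_i/2\ge|WP_i-1|$. ∎

### The functional

Let $x:\Gamma\to\mathbb R$. For $r\in\Gamma^m$ and $S\subseteq[m]$, write $r_S=\sum_{i\in S}r_i$ and $\tau_r=x(r_{[m]})$. When $\tau_r\ne0$, define
$$Z^r(s)=\big(x(s+r_S)/\tau_r\big)_{S\subseteq[m]},\qquad\phi_i^r=(WP_i)\circ Z^r,\qquad\beta^r=(WQ)\circ Z^r.$$
Set
$$\Phi(x)=\sum_{r\in\Gamma^m:\ \tau_r\ne0}\tau_r^{\,k}\,\Psi(\phi_0^r,\dots,\phi_n^r,\beta^r).$$
Lemmas 1 and 2(a) give:
$$\text{if $\mathcal D$ is unsolvable, then $\Phi(x)\ge0$ for all $\Gamma$ and all $x$.}\tag{6}$$

A *cube system* is a $(d+1)\times k$ matrix with entries in $\{0,1\}$, where $m\le d\le m+2$, in which every vector $(1,\omega)$ with $\omega\in\{0,1\}^d$ occurs as a column at least $2g/2^d$ times.

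**Lemma 3.** One can compute an integer $N_0\ge1$, cube systems $B_1,\dots,B_J$ and signs $\zeta_j\in\{\pm1\}$ such that, for all $\Gamma$ and $x$,
$$N_0\Phi(x)=\sum_{j=1}^J\zeta_jT_{B_j}(x).$$

*Proof.* Consider a term of (4) with $j\in\{0,1,2\}$ summation variables besides $s$. Together with $r_1,\dots,r_m$, these variables are the directions of a cube of dimension $d=m+j$ based at $s$.

The four factors $W$ contribute $\tau_r^{-2g}$ times the product of the values of $x$ at the corners of this cube, each to the power $4b/2^j=2g/2^d$. After multiplying by $\tau_r^k$, the remaining factor is $\tau_r^D$ times a polynomial of degree at most $8|\mathcal R|+8<D$ in the ratios $x(\text{corner})/\tau_r$.

This remaining factor is a rational combination of monomials of degree $D$ in $\tau_r$ and the corner values. Each monomial is divisible by $\tau_r$, so the restriction $\tau_r\neq0$ can be dropped. Each monomial then yields $T_B(x)$ for a cube system $B$. Clear denominators, and repeat systems to make all coefficients $\pm1$. ∎

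## 5. A solution makes $\Phi$ very negative

Call $\xi_1,\dots,\xi_\ell\in\Gamma$ a *frame* if there is a number $p$, either 0 or an odd prime, such that for all integers $e_i$ with $|e_i|\le8$,
$$\sum_ie_i\xi_i=0\iff e_i\equiv0\pmod p\ \text{ for all }i.$$
Congruence modulo 0 means equality.

Every sufficiently large abelian group of odd order has a frame of size $\ell$. Indeed, if some $\gamma$ has order greater than $17^\ell$, take $\xi_i=17^{i-1}\gamma$ and $p=0$. Otherwise the exponent is at most $17^\ell$, and a large group of bounded exponent contains $\mathbb F_p^\ell$ for some prime $p$.

**Lemma 4.** Suppose $\mathcal D$ is solvable, and let $N\ge1$. On every sufficiently large abelian group $\Gamma$ of odd order there is an odd function $x:\Gamma\to\mathbb R$ with
$$\|x\|_\infty=O(1),\qquad|\operatorname{supp}x|=O(2^N),\qquad\Phi(x)=-m^N+O\big((m-1)^N\big).$$
The implied constants do not depend on $N$ or $\Gamma$.

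*Proof.* Fix a solution $(a_i)$. We construct disjoint sets $A_i\subseteq\{0,1\}^t$, for a suitable $t$. Let $A_0=\{0\}$. If $i\ne0$ is not the last index of a triple in $\mathcal M$, let $A_i$ consist of $a_i$ standard basis vectors, using different vectors for different $i$. For $(i,j,l)\in\mathcal M$, let $A_l=A_i+A_j$. Then
$$|A_i|=a_i\ \text{ for all }i,\qquad1_{A_i}*1_{A_j}=1_{A_l}*1_{A_0}\ \text{ for }(i,j,l)\in\mathcal M.\tag{7}$$
Put $U=\bigcup_iA_i$.

Take a frame of size $1+t+N$. Denote integer combinations of its elements by their coefficient vectors, split into blocks of sizes $1,t,N$. Let $\sigma=(0,0,2\cdot\mathbf 1)$. Define
$$x(\pm\sigma)=\pm1,\qquad x\big(\pm(1,u,y)\big)=\pm c_i\quad\text{for }u\in A_i,\ y\in\{\pm1\}^N,$$
and let $x=0$ elsewhere. The listed points are distinct. Any relation with coefficients $\pm1$ among at most four of them holds coordinatewise modulo $p$.

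*Step 1: the points that contribute.* Call $s$ *active for $r$* if $\tau_r\ne0$ and one of $\phi_0^r(s),\dots,\phi_n^r(s),\beta^r(s)$ is nonzero. In that case every corner $s+r_S$ lies in $\operatorname{supp}x$, because of the factor $W$. By Lemma 2(c), $x(s)/\tau_r=c_i$ for some $i$. Since the $c_i$ are distinct primes, $\tau_r=\pm1$, so $r_{[m]}=\pm\sigma$.

As $x$ is odd, $Z^{-r}(-s)=Z^r(s)$, so $r$ and $-r$ contribute equally to $\Phi$. We may thus assume $r_{[m]}=\sigma$. Then $s=(1,u,y)$ with $u\in A_i$. Since $s+\sigma\in\operatorname{supp}x$ and $3\not\equiv\pm1$, we have
$$s=(1,u,-\mathbf 1),\qquad s+\sigma=(1,u,\mathbf 1).$$
In particular, at most $|U|$ points are active for any $r$. So each $r$ contributes $O(1)$ to $\Phi(x)$.

*Step 2: the directions that contribute.* Let $s$ be active as above. The opposite corners $s+r_S$ and $s+r_{[m]\setminus S}$ sum to $(2,2u,0)$. Their first coordinates lie in $\{0,\pm1\}$, which leaves two possibilities.

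- Both first coordinates are 1. Then both middle blocks equal $u$, since they are $0/1$ vectors whose sum is congruent to $2u$.
- We have $p=3$, and one of the two corners is $\pm\sigma$. Then both last blocks are congruent to $\pm\mathbf 1$.

So the last block of every corner is congruent to a vector in $\{\pm1\}^N$. If that vector is nonconstant, the corner has the form $(1,u,y)$.

Let $I_j\subseteq[N]$ be the set of positions where the last block of $s+r_j$ is congruent to $+1$. For $j\notin S$ we have
$$(s+r_{S\cup\{j\}})+s=(s+r_S)+(s+r_j).$$
Use this relation inductively, together with $3\not\equiv\pm1$. It shows that the $I_j$ are disjoint, and that the last block of $s+r_S$ is $+1$ exactly on $\bigcup_{j\in S}I_j$. Taking $S=[m]$ shows that the $I_j$ cover $[N]$.

There are $O((m-1)^N)$ tuples $r$ for which some $I_j$ is empty. Indeed, $r$ is determined by the points $s,s+r_1,\dots,s+r_m$, and each of these has $O(1)$ possibilities once the partition is given.

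If every $I_j$ is nonempty, then the last block of each $s+r_j$ is nonconstant. Hence
$$r_j=(0,0,2\cdot1_{I_j})\quad\text{for all }j.\tag{8}$$

*Step 3: the main term.* There are $m^N-O((m-1)^N)$ ordered partitions of $[N]$ into $m$ nonempty parts. Each gives a different tuple (8). For such a tuple, $Z^r(1,u,-\mathbf 1)=c_i\mathbf 1$ whenever $u\in A_i$. By Lemma 2(b) and Step 1, $\beta^r=0$ and $\phi_i^r$ is the indicator function of $\{(1,u,-\mathbf 1):u\in A_i\}$.

By (7) we get $\Psi_1=0$ and $\Psi=-1/2$. Adding the equal contribution from $r_{[m]}=-\sigma$ proves the lemma. ∎

## 6. Removing the signs

Call $z:\Gamma\to\mathbb C$ *admissible* if
$$z(0)=1,\qquad z(-\gamma)=\overline{z(\gamma)},\qquad\sum_\gamma|z(\gamma)|^2\le V,\qquad\mu(z)^2\le\tfrac34,$$
where $\mu(z)=\max_{\gamma\ne0}|z(\gamma)|$. Write $\delta_B(z)=T_B(z)-1$. This is real for admissible $z$, as the substitution $r\mapsto-r$ shows. For $\epsilon\in\{\pm1\}^k$, let $B^\epsilon$ be the matrix $B$ with its $i$th column multiplied by $\epsilon_i$.

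A nonzero affine map $a:\{0,1\}^d\to\Gamma$ is nonzero on at least half of the cube. For a nonconstant map, this follows by pairing the points along a direction with nonzero increment. So every term of $\delta_{B^\epsilon}(z)$ has at least $g$ factors at nonzero frequencies. The next lemma sums these terms with a loss in the exponent that does not depend on $m$.

**Lemma 5.** If $B$ is a cube system and $z$ is admissible, then $|\delta_{B^\epsilon}(z)|\le C_*\,\mu(z)^{g-2}$ for every $\epsilon$.

*Proof.* Write $\mu=\mu(z)$. Since $|z|\le1$ and $|z|$ is even,
$$|\delta_{B^\epsilon}(z)|\le\sum_{a\ne0}\ \prod_{\omega\in\{0,1\}^d}|z(a(\omega))|^{2g/2^d},$$
where $a$ ranges over affine maps. Note that $2g/2^d\ge2$. There are at most $2^{2^{m+2}}$ possible zero sets $Y=a^{-1}(0)$. It suffices to show that each contributes at most $V^{m+3}\mu^{g-2}$.

Suppose $|Y|\le2^d/4$. The map $a$ is determined by its values at the origin and the $d$ unit vectors. Set aside two factors at each of these corners. The remaining factors have product at most $\mu^{3g/2-2(d+1)}\le\mu^g$, because $g/2\ge2^{m+1}\ge2(m+3)$. The contribution is therefore at most $V^{d+1}\mu^g$.

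Suppose $|Y|>2^d/4$ and $Y$ is the zero set of a nonzero affine map. That map is nonconstant, so $Y$ contains no edge in some direction $i$. Fix $\omega\in Y$, and let $\omega'\notin Y$ be its neighbour in direction $i$.

For each $j\ne i$, one of the $2^{d-2}$ squares in directions $i,j$ contains two points of $Y$. These two points differ in coordinate $j$. So, for any affine map vanishing on $Y$, the $j$th increment is $0$, $1$ or $-1$ times the $i$th increment, with a multiplier depending only on $Y$ and $j$. Such a map is therefore determined by its value at $\omega'$. Setting aside two factors at $\omega'$ bounds the contribution by $V\mu^{g-2}$. ∎

Take $B_j$ and $\zeta_j$ from Lemma 3. Let $L_*$ be the direct sum of the following systems.

- **(I)** One copy of $B_j^\epsilon$, for each $j\le J$ and each $\epsilon\in\{\pm1\}^k$ with $\prod_i\epsilon_i=\zeta_j$.
- **(II)** $JC_*2^{k-g+1}$ copies of the equation $\sum_{i=1}^{g-2}\epsilon_iy_i=0$, for each $\epsilon\in\{\pm1\}^{g-2}$.
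- **(III)** $H'$ copies of the equation $y_1+\dots+y_{g-4}=y'_1+\dots+y'_{g-4}$.

Here $H$ denotes the total number of systems in (I) and (II), and $H'$ is any integer with $H'\ge2HC_*^2$.

**Proposition 6.** Let $z=e+\mathrm ix$ be admissible, with $e$ and $x$ real. Then $T_{L_*}(z)>0$ and
$$\log T_{L_*}(z)\ge2^{k-1}N_0\Phi(x).\tag{9}$$
If $e$ vanishes outside 0, then also
$$\log T_{L_*}(z)\le2^{k-1}N_0\Phi(x)+H'\sum_\gamma|x(\gamma)|^{2g-8}.\tag{10}$$

*Proof.* We have $z(\pm\gamma)=e(\gamma)\pm\mathrm ix(\gamma)$. Expand $T_{B_j^\epsilon}(z)$ accordingly, and sum over all $\epsilon$ with product $\zeta_j$. Only the term using $e$ in every factor and the term using $x$ in every factor survive. Since $\mathrm i^k=1$,
$$\sum_{B\in\mathrm{(I)}}\delta_B(z)=2^{k-1}\Big(N_0\Phi(x)+\sum_j\delta_{B_j}(e)\Big).$$
Similarly,
$$\sum_{B\in\mathrm{(II)}}\delta_B(z)=2^{k-1}JC_*\sum_{\gamma\ne0}e(\gamma)^{g-2}\ge2^{k-1}JC_*\,\mu(e)^{g-2}.$$
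The function $e$ is admissible, so Lemma 5 gives
$$\sum_{B\in\mathrm{(I)},\mathrm{(II)}}\delta_B(z)\ge2^{k-1}N_0\Phi(x),\tag{11}$$
with equality if $e$ vanishes outside 0.

Write $\mu=\mu(z)$. Every system in (I) or (II) satisfies
$$|\delta_B(z)|\le C_*\mu^{g-4}\le1/2.$$
For (I) this follows from Lemma 5 and (5). For (II) use $\sum_{\gamma\ne0}|z(\gamma)|^{g-2}\le V\mu^{g-4}$. Each system in (III) has $\delta_B(z)=\Delta$, where
$$\Delta=\sum_{\gamma\ne0}|z(\gamma)|^{2g-8},\qquad\mu^{2g-8}\le\Delta\le V\mu^{2g-10}\le1/2.$$

So all factors of $T_{L_*}(z)=\prod_B(1+\delta_B(z))$ are positive. For $|\delta|\le1/2$ we have $\log(1+\delta)\ge\delta-\delta^2$. With (11), this gives
$$\log T_{L_*}(z)\ge2^{k-1}N_0\Phi(x)-HC_*^2\mu^{2g-8}+H'\Delta/2\ge2^{k-1}N_0\Phi(x).$$
This is (9). For (10), use $\log(1+\delta)\le\delta$ and the equality case of (11). ∎

## 7. Proofs of Theorems A and B

Let $L$ be obtained from $L_*$ by repeating every column $\nu$ times. Then $t_L(F)=T_{L_*}(\hat F^{\,\nu})$. The entries of $L$ lie in $\{0,\pm1\}$, and its columns generate the full integer lattice. Every $r\neq0$ has $v_i\cdot r\ne0$ for at least $g-2$ indices, so (1) applies. Once $H'$ is specified, $L$ is computable from $\Pi$.

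### The solvable case of both theorems

Suppose $\mathcal D$ is solvable. The following argument works for any permitted $H'$.

Take $x$ from Lemma 4, and put $\kappa=(C_02^N)^{-\nu}$. Choose the constant $C_0$, independent of $N$ and $\Gamma$, so that $\sum_\gamma|\kappa x(\gamma)|^{1/\nu}\le1$. Define $h$ on $G$ by
$$\hat h=\mathrm i^{\nu}(\kappa x)^{1/\nu},$$
using real odd roots. The function $\hat h$ is odd and purely imaginary. So $h$ is real and odd, and $|h|\le1$.

Since $\nu^2\equiv1\pmod4$, the function $F=1+h$ satisfies $\hat F^{\,\nu}=1_{\{0\}}+\mathrm i\kappa x$. This is admissible, because $x$ is odd and $\sum_\gamma|\kappa x(\gamma)|\le1$. The functional $\Phi$ is homogeneous of degree $k=2g+D$. For large $N$, inequality (10) and Lemma 4 therefore give
$$\log t_L(F)\le-\kappa^{2g-8}\big(\kappa^{D+8}m^N-O(2^N)\big).$$
By the choice of $m$,
$$\kappa^{D+8}m^N=C_0^{-\nu(D+8)}4^{\nu N}.$$
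We can thus fix $N$ and $\eta_0>0$ such that $t_L(F)\le1-\eta_0$ in every sufficiently large $G$ of odd order.

The function $f=F/2$ takes values in $[0,1]$ and has mean $1/2$. Since $1-f(y)=f(-y)$,
$$t_L(1-f)=t_L(f)\le2^{-K}(1-\eta_0).$$
Together with (1), this proves part 2 of both theorems.

### The unsolvable case of Theorem A

Take $(\nu,V)=(1,3)$ and $H'=2HC_*^2$. Let $|G|$ be odd, and let $f:G\to[0,1]$ have mean $\alpha\ge2/5$. Put $z=\hat f/\alpha$. By Parseval's identity,
$$\sum_\gamma|z(\gamma)|^2\le1/\alpha\le5/2.$$
Every nonzero $\gamma$ differs from $-\gamma$, so $2\mu(z)^2\le3/2$. Thus $z$ is admissible. Now (6) and (9) give $t_L(f)\ge\alpha^K$.

If both colour classes have density at least $2/5$, the commonness inequality follows by convexity. Otherwise one class has density greater than $3/5$. That class alone contributes at least $(3/5)^K\ge2^{1-K}$, since $K\ge4$. This proves Theorem A. ∎

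### The unsolvable case of Theorem B

Take $(\nu,V)=(p,\lceil1/\alpha_0\rceil)$. Each column is repeated $p$ times, so $L$ is translation-invariant over $\mathbb F_p$. Let $L_0$ be the part of $L$ coming from (I) and (II). It has $K_0$ variables, say, and does not depend on $H'$.

Let $f:G=\mathbb F_p^n\to[0,1]$ have mean $\alpha\ge\alpha_0$, and put $F=f/\alpha$. We claim that $t_{L_0}(F)\ge c$ for a computable $c>0$ independent of $n$ and $f$.

We use the following consequence of the effective density Hales–Jewett theorem [Pol]. Given $d$ and a rational $\delta>0$, one can compute $M$ such that every subset of $\mathbb F_p^M$ of density at least $\delta$ contains a $d$-dimensional affine subspace.

Choose a basis of $\ker L_0$ over $\mathbb F_p$ that contains the all-ones vector. This represents a random solution as $(\varphi(w_1),\dots,\varphi(w_{K_0}))$, where the $w_i\in\mathbb F_p^d$ are fixed and $\varphi:\mathbb F_p^d\to G$ is a uniformly random affine map.

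Put $\delta=\alpha_0/4$. The set $S=\{F\ge1/2\}$ has density at least $2\delta$. For a random affine map $\psi:\mathbb F_p^M\to G$, the set $\psi^{-1}(S)$ therefore has density at least $\delta$ with probability at least $\delta$. In that event, $\psi\circ\iota$ maps into $S$ for some affine injection $\iota:\mathbb F_p^d\to\mathbb F_p^M$. There are at most $p^{M(d+1)}$ such injections, and each $\psi\circ\iota$ is uniformly distributed. This proves the claim, with $c=2^{-K_0}\delta p^{-M(d+1)}$.

Now choose $H'\ge2HC_*^2$ so that
$$c\,\big(1+(3/4)^{g-4}\big)^{H'}\ge1.$$
Let $z=\hat F^{\,p}$. Since $|\hat F|\le1$, we have $\sum_\gamma|z(\gamma)|^2\le V$.

If $\mu(z)^2\le3/4$, then $z$ is admissible, and (6) and (9) give $t_L(F)\ge1$. Otherwise each equation from (III) contributes a factor of at least $1+(3/4)^{g-4}$, and again $t_L(F)\ge1$. Hence $t_L(f)\ge\alpha^K$. Commonness follows as in Theorem A. ∎

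## 8. Proof of Theorem C

We find $B$ and a signed function $h$ with $t_B(h)<0$. We then multiply $h$ by a quadratic phase that suppresses every proper nonempty subconfiguration. Quadratic constructions in this subject go back to Gowers [Gow], and Altman [Alt] used tensor products to suppress subsystems. The choice of $h$ is in the spirit of the moment arguments in [FPZ, DLZ]. Notation in this section is independent of §§2–7.

**Step 1: the configuration.** Let $m$ be a large multiple of 10. Choose $m^2$ independent uniform points of $\mathbb F_2^m$. The *rank* of a set is the size of a largest affinely independent subset. With probability tending to 1, both of the following hold.

- (R1) Any $t$ of the points, where $1\le t\le1.8m$, have rank greater than $t/2$. In particular, the points are distinct.
- (R2) For any $0.9m$ disjoint pairs of the points, the differences span a space of dimension greater than $0.6m$.

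If (R1) fails for a given $t$-tuple, then at least $t/2$ of its points lie in the affine span of their predecessors, and that span has size at most $2^{0.9m}$. This has probability at most $2^t2^{-0.05mt}$, and there are at most $m^{2t}$ tuples.

If (R2) fails for given pairs, then at least $0.3m$ of the independent uniform differences lie in the span of their predecessors, which has dimension at most $0.6m$. This has probability at most $2^m2^{-0.12m^2}$, and there are at most $m^{4m}$ choices of pairs. Union bounds prove both assertions.

Fix points satisfying (R1) and (R2). Call a set *null* if every polynomial of degree at most 2 over $\mathbb F_2$ sums to zero on it. These polynomial functions form a space of dimension $1+m+\binom m2<m^2$, so our points contain a nonempty null set. Let $B$ be a minimal one.

Summing the constant 1 shows that $|B|$ is even. The restrictions of affine functions to $B$ form a self-orthogonal subspace of $\mathbb F_2^B$, whose dimension is the rank of $B$. So this rank is at most $|B|/2$, and (R1) gives $|B|>1.8m$.

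**Step 2: a negative value.** Let $G$ be an $\mathbb F_2$-space of large order $N$. Choose $h:G\to\{\pm1\}$ uniformly at random. Then
$$Y:=t_B(h)=\sum_{S\subseteq G}\pi(S)\prod_{y\in S}h(y),$$
where $\pi(S)$ is the probability that $S$ is the set of values taken an odd number of times by $\varphi|_B$.

There are $N^{m+1}$ affine maps $\varphi$, so every nonzero $\pi(S)$ is at least $N^{-m-1}$. Hence
$$\mathbb EY^2=\sum_S\pi(S)^2\ge N^{-m-1}.$$
If every value is taken an even number of times, then $\varphi$ is constant on each pair of some perfect matching of $B$. By (R2),
$$\mathbb EY=\pi(\emptyset)=O_B(N^{-0.6m}).$$

Bonami's lemma [OD, Chapter 9] states that a polynomial $Y$ of degree at most $d$ in independent uniform signs satisfies $\mathbb EY^4\le9^d(\mathbb EY^2)^2$. With Hölder's inequality it gives
$$\mathbb E|Y|\ge3^{-|B|}(\mathbb EY^2)^{1/2}\ge3^{-|B|}N^{-(m+1)/2}.$$
For large $N$ this exceeds $\mathbb EY$. So we can fix $h$ with $t_B(h)<0$.

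**Step 3: suppressing proper subsets.** On $\mathbb F_2^\ell\times\mathbb F_2^\ell\times\mathbb F_2$, let $\chi(u,u',w)=(-1)^{u\cdot u'+w}$. For $B'\subseteq B$,
$$t_{B'}(\chi)=\Big(\mathbb E_a(-1)^{\sum_{v\in B'}a(v)}\Big)\Big(\mathbb E_{a,a'}(-1)^{\sum_{v\in B'}a(v)a'(v)}\Big)^{\ell},$$
where $a,a'$ are independent uniform affine functions $\mathbb F_2^m\to\mathbb F_2$.

For $B'=B$ this equals 1, since $B$ is null. Suppose $\emptyset\ne B'\subsetneq B$. Then $B'$ is not null, and products of two affine functions span the polynomials of degree at most 2. So the bilinear form $\sum_{v\in B'}a(v)a'(v)$ is nonzero, and $|t_{B'}(\chi)|\le2^{-\ell}$.

Let $f=(1+h\otimes\chi)/2$. Expand the products, using $t_{B'}(h\otimes\chi)=t_{B'}(h)\,t_{B'}(\chi)$ and the fact that $|B|$ is even. We obtain
$$t_B(f)+t_B(1-f)=2^{1-|B|}\big(1+t_B(h)+O_B(2^{-\ell})\big).$$
For large $\ell$ this is less than $2^{1-|B|}$. The function $f$ is the indicator of a set, so $B$ is not common. ∎
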